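# Two commutators, flat bundles, and the Milnor–Wood inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on a closed manifold of dimension at least 3, every smooth isotopy is homotopic to a product of two commutators, and that this bound cannot be lowered. In particular, the identity component of the diffeomorphism group of every closed 4–manifold is uniformly perfect and bounded. It follows that if $\dim M\ge 3$, then every bundle with structure group $\mathrm{Diff}_0(M)$ over a closed oriented surface of genus $>1$ is flat. The same method shows that every smooth orientation-preserving action of such a surface group on the circle extends smoothly over the disk.

## 1 Introduction

How many commutators does it take to write a diffeomorphism? Let $M$ be a closed connected manifold, let $G(M)=\mathrm{Diff}_0(M)$ be the identity component of its group of $C^\infty$ diffeomorphisms, and let $\tilde G(M)$ be the universal covering group. Thurston [Th] showed that these groups are perfect, but his proof gives no bound on the number of commutators.

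The question has a geometric meaning. A bundle with structure group $G(M)$ over a closed oriented surface of genus $h$ is classified by a central element of $\tilde G(M)$. It has a flat structure with holonomy in $G(M)$ exactly when this element is a product of $h$ commutators. For the circle, the Milnor–Wood inequality [Mi], [Wo] says that $h$ must grow with the Euler number.

Calegari [Ca] discovered that the plane is quite different: genus 2 suffices for every Euler number. He multiplies together the images of a twist under a dilation or a translation, so that the commutator of the product with the dilation or translation telescopes to a single twist. Thus one handle of the base can carry an error along an orbit, and a second handle can cancel it. We show that two handles suffice for every closed manifold of dimension at least 3.

Burago, Ivanov and Polterovich [BIP] asked for which $M$ the group $G(M)$ is *uniformly perfect*, meaning that a bounded number of commutators suffices. They also asked when it is *bounded*, meaning that every conjugation-invariant norm on it is bounded. They proved both properties for spheres and for closed 3–manifolds, with 4 and 10 commutators respectively. Tsuboi [Ts1], [Ts2] obtained 5 commutators in odd dimensions, and 4 in even dimensions when there are no handles of middle index. In even dimensions at least 6 he obtained a bound which depends on $M$. Bowden, Hensel and Webb [BHW] showed that there is no bound for closed orientable surfaces of positive genus. These papers leave open the case of dimension 4, and the existence of a bound independent of $M$ in even dimensions.

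### 1.1 Statement of results

Section 2 collects standard material on supports and general position, and experts may wish to pass over it. Section 3 turns the telescoping construction into a way of hiding one commutator inside another. Section 4 uses finger moves to factor an arbitrary isotopy into four pieces with displaceable supports. In Section 5 we combine these to prove our main result.

**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension at least 3. Every element of $\tilde G(M)$, and hence every element of $G(M)$, is a product of two commutators.*

For tori, one commutator is not enough in $\tilde G(M)$; see Example 5.2.1. By the results quoted above, the hypothesis on the dimension cannot be dropped. The factorization also gives the following, which together with Theorem A answers the questions of [BIP] in dimension 4.

**Theorem B.** *If $M$ is closed and connected of dimension at least 3, then $G(M)$ is bounded.*

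Theorem A rules out any inequality of Milnor–Wood type over surfaces for these fibers. Unbounded Euler classes for Seifert fibered 3–manifolds were found earlier by Mann [Ma].

**Theorem C.** *Let $M$ be closed and connected of dimension at least 3. Every $M$–bundle with structure group $G(M)$ over a closed oriented surface of genus at least 2 has a $C^\infty$ flat structure.*

Section 6 concerns extension problems. Ghys [Gh] showed that the action of the whole group $\mathrm{Diff}^+(S^1)$ does not extend smoothly over the disk. Actions of surface groups extend after handles are added to the surface; see Bowden [Bo]. Mann and Tshishiku [MT, Section 2.1] asked whether the lifts of Fuchsian actions to finite covers of the circle extend as they are. In fact every action does.

**Theorem D.** *Let $\Sigma$ be a closed oriented surface of genus at least 2. Every homomorphism $\pi_1(\Sigma)\to\mathrm{Diff}^+(S^1)$ extends to a $C^\infty$ action on the closed disk.*

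### 1.2 Sources of the method

Commutator calculations with displaced supports are classical, and the versions in Section 2.1 are essentially those of [BIP] and [Ts1]. Factoring an isotopy by keeping one skeleton away from another is the method of those papers and of [Ts2]. Reordering finger moves and Whitney moves is a familiar device in 4–dimensional topology; see [Qu] and [FQ]. What we add is Proposition 3.2.1, and the use of this reordering to obtain a factorization whose length does not depend on $M$.

## 2 Supports and general position

### 2.1 Isotopies and commutators

For a manifold $M$ without boundary, not necessarily compact, $\tilde G(M)$ denotes the group of compactly supported isotopies starting at the identity, up to homotopy rel endpoints. An element acts on $M$ by its final diffeomorphism.

For $U\subset M$ open, let $\tilde G_U\subset \tilde G(M)$ be the subgroup represented by isotopies with compact support in $U$. We say that $g$ is *supported in* a set $Y$ if $g\in\tilde G_{\operatorname{int}Y}$. Conjugating an isotopy by $g$ involves only the final diffeomorphism of $g$. So $g\tilde G_Ug^{-1}=\tilde G_{g(U)}$, and $g$ commutes with $\tilde G_U$ whenever it acts as the identity on $U$.

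We write $[x,y]=xyx^{-1}y^{-1}$, and $x\sim y$ if $x$ and $y$ are conjugate. If $x\sim y$, then $xy^{-1}$ is a commutator. In any group,

$$Exy\sim Ey\,(ExE^{-1}),\qquad Eyx\sim E\,(E^{-1}xE)\,y. \tag{1}$$

**Theorem 2.1.1** (Thurston [Th]; see also [Ba], [HRT]). *The group $\tilde G(M)$ is perfect.*

The next lemma is the finite form of the telescoping construction.

**Lemma 2.1.2.** *Let $B_1,\dots,B_m$ be disjoint open sets, and let $E\in\tilde G(M)$ satisfy $E(B_i)=B_{i+1}$ for $i<m$. Let $\kappa_i\in\tilde G_{B_i}$, and let $h$ commute with every $\tilde G_{B_i}$. Then*
$$Eh\,\kappa_1\cdots\kappa_m\sim Eh\,\kappa_m'\cdots\kappa_1',\qquad\text{where } \kappa_i'=E^{m-i}\kappa_iE^{i-m}.$$

*Proof.* Commute $\kappa_1$ past $h$ and apply (1). This deletes $\kappa_1$ and replaces $\kappa_2$ by $\kappa_2(E\kappa_1E^{-1})$. Continue by induction. ∎

**Lemma 2.1.3.** *If $V$ is closed, every element of $\tilde G(V\times\mathbb R)$ is a product of two commutators.*

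*Proof.* Write the element as $z=z_m\cdots z_1$, where the $z_i$ are commutators of elements supported in $B_1=V\times J$ for a bounded open interval $J$. Choose $E$ so that the sets $B_i=E^{i-1}(B_1)$, $i\le m$, are disjoint. The product $z'=\prod_i E^{i-1}z_iE^{1-i}$ is a single commutator, since its factors are commutators in groups which commute with each other.

Put $z''=E^{m-1}zE^{1-m}$. By Lemma 2.1.2, $Ez''=gEz'g^{-1}$ for some $g$. Hence $z''=[E^{-1},g]\,(gz'g^{-1})$. ∎

### 2.2 Thin handlebodies

From now on, except in Sections 3 and 6, $M$ is closed and connected of dimension $n\ge3$. Put
$$d=\lfloor (n-1)/2\rfloor .$$
A *complex* is a subcomplex of a smooth triangulation of $M$, and regular neighborhoods are compact and smooth.

**Definition 2.2.1.** A *thin handlebody* is a regular neighborhood of a complex of dimension at most $d$, called its *spine*. Equivalently, it is a compact codimension zero submanifold built from handles of index at most $d$. It need not be connected. A *skeleton* is the $d$–skeleton of a smooth triangulation.

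We use two standard facts.

**(H1)** If $H$ is a thin handlebody and $\Gamma$ is a complex of dimension at most $d$, then every neighborhood of $H\cup\Gamma$ contains a thin handlebody with $H\cup\Gamma$ in its interior. To see this, enlarge $H$ slightly so that $\partial H$ is transverse to $\Gamma$, and attach handles along the part of $\Gamma$ outside $H$.

**(H2)** If $R$ is a regular neighborhood of the $j$–skeleton of a triangulation, then the closure of $M\setminus R$ is a regular neighborhood of a copy of the dual $(n-j-1)$–skeleton.

**Lemma 2.2.2.** *Let $Y$ be a thin handlebody, and $R$ a regular neighborhood of a skeleton.*

1. *Some $f\in\tilde G(M)$ takes $Y$ into $\operatorname{int}R$.*
2. *If $Y\cap R=\emptyset$, some $f$ is the identity on $R$ and takes $Y$ into any prescribed exterior collar of $R$.*
3. *Suppose $n$ is even. In either case, let $R'$ be a thin handlebody disjoint from $Y$, from $R$ and from the collar. Then $f$ may also be taken to be the identity on $R'$.*

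*Proof.* Shrink $Y$ close to its spine. The dual complex $L^*$ in (H2) has dimension $n-d-1$, so a small perturbation moves the spine off $L^*$. The complement of $R\cup L^*$ is a product $\partial R\times\mathbb R$, and we push along the second factor. This proves (1) and (2).

If $n$ is even, then $(d+1)+d<n$. So the track of the spine can be perturbed to miss the spine of $R'$, and $f$ can be made the identity near the latter. Now conjugate $f$ by a diffeomorphism, supported near $R'$, which shrinks $R'$ into this neighborhood. ∎

## 3 Hiding a commutator

In this section $M$ is any manifold without boundary. We construct a fixed element $\omega_0$ whose product with any element of a large family is a single commutator. The idea is to let two conjugate diffeomorphisms run through the same chain of sets in opposite directions.

### 3.1 Pockets

**Lemma 3.1.1.** *In any group, a product of two commutators can be written as $\kappa_1\cdots\kappa_6$ with $\kappa_6\cdots\kappa_1=1$.*

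*Proof.* The triple $x,\ y,\ (yx)^{-1}$ has product $[x,y]$, and its product in the reverse order is trivial. Concatenate two such triples. ∎

**Definition 3.1.2.** Let $Y\subset M$ be compact. A *pocket* for $Y$ consists of an open set $\Pi\cong V\times\mathbb R$ disjoint from $Y$, with $V$ closed, and an element $f\in\tilde G(M)$ such that
$$f(Y)\subset V\times(-1,0),\qquad f=\mathrm{id}\ \text{ on } V\times[0,\infty).$$
Pockets $(\Pi_1,f_1)$ for $Y_1$ and $(\Pi_2,f_2)$ for $Y_2$ are *independent* if the $\Pi_i$ are disjoint from each other and from $Y_1\cup Y_2$, if $f_1$ is the identity on $\Pi_2$, and if $f_2$ is the identity on $\Pi_1$.

The sets $Y_1$ and $Y_2$ may overlap. We also allow $Y_2=\Pi_2=\emptyset$ and $f_2=1$.

**Construction 3.1.3.** In $V\times\mathbb R$, consider the slabs $S_j=V\times(2j+1,2j+2)$, and put $B_i=S_{7+i}$ for $1\le i\le6$. Choose compactly supported orientation-preserving diffeomorphisms $c,\tau$ of $\mathbb R$, acting on the second factor, as follows.

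- The map $c$ is translation by $2$ on $S_{-1},\dots,S_5$, and translation by $-2$ on $B_2,\dots,B_6$.
- The map $\tau$ is supported in $(2,\infty)$, and is translation by $14$ on $S_1,\dots,S_6$.

Regard them as elements of $\tilde G(V\times\mathbb R)$ by linear isotopy, and put $e=\tau c\tau^{-1}$. Then we have chains of translations
$$e\colon\ S_{-1}\to S_0\to B_1\to B_2\to\cdots\to B_6,\qquad\qquad c\colon\ B_6\to B_5\to\cdots\to B_1 .$$
Since $c(0)=2$, the element $e^{-1}c=\tau\,(c^{-1}\tau^{-1}c)$ is supported in $V\times(0,\infty)$.

### 3.2 Absorption

**Proposition 3.2.1.** *Suppose $Y_1,Y_2$ have independent pockets. There is an element $\omega_0$ supported in $\Pi_1\cup\Pi_2$ such that $y_1y_2\omega_0$ is a single commutator in $\tilde G(M)$ whenever each $y_i$ is supported in $Y_i$.*

*Proof.* Carry out Construction 3.1.3 in each pocket, obtaining $c_i,\tau_i,e_i$. Define
$$C=f_2^{-1}c_2^{-1}c_1f_1,\qquad E=f_2^{-1}e_2^{-1}e_1f_1,\qquad \omega_0=EC^{-1}.$$
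The element $\tau_1\tau_2$ commutes with $f_1$ and $f_2$, so it conjugates $C$ to $E$. The element $f_2$ acts trivially on $\Pi_1$ and on the support of $e_2^{-1}c_2$. Therefore $\omega_0=(e_1c_1^{-1})(e_2^{-1}c_2)$, which is supported in the pockets.

On $S_0$ and the $B_i$ of the first pocket, $E$ and $C$ act as $e_1$ and $c_1$. On the corresponding slabs of the second pocket, $E^{-1}$ and $C^{-1}$ act as $e_2$ and $c_2$. Moreover $E(Y_1)$ lies in the slab $S_0$ of the first pocket, and $E^{-1}(Y_2)$ lies in the slab $S_0$ of the second.

We will find $\kappa$, supported in the twelve slabs $B_i$, such that
$$C\kappa\sim C\qquad\text{and}\qquad y_1y_2E\kappa\sim E. \tag{2}$$
Then $y_1y_2\omega_0=(y_1y_2E\kappa)(C\kappa)^{-1}$ is a commutator.

Put $y_1^+=Ey_1E^{-1}$ and $y_2^-=E^{-1}y_2E$. These are supported in the two slabs $S_0$. The elements $y_1,y_2$ commute with everything supported in the pockets, so two applications of (1) give
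$$y_1y_2E\kappa\ \sim\ Ey_1y_2\kappa\ \sim\ E\kappa y_1^+y_2\ \sim\ Ey_2^-\kappa y_1^+ .$$

In each pocket, identify all the slabs by translation. Let $\kappa_1,\dots,\kappa_6$ be the components of $\kappa$ in the first pocket, and $\lambda_1,\dots,\lambda_6$ its components in the second. Apply Lemma 2.1.2 to one pocket at a time. It shows that (2) holds provided that
$$\kappa_1\cdots\kappa_6=1,\qquad \kappa_6\cdots\kappa_1\,y_1^+=1,$$
$$\lambda_6\cdots\lambda_1=1,\qquad y_2^-\,\lambda_1\cdots\lambda_6=1 .$$
By Lemma 2.1.3, the inverses of $y_1^+$ and $y_2^-$ are products of two commutators in the group of a slab. So these equations can be solved by Lemma 3.1.1. ∎

It is essential that $\omega_0$ depends only on the pockets, and not on $y_1$ or $y_2$.

## 4 Factoring an isotopy

The goal of this section is to write any element of $\tilde G(M)$ as a product of four elements supported in thin handlebodies. Two of these handlebodies must avoid a prescribed complex, which will later carry the pockets.

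In Sections 4.1 and 4.2, $X\subset M$ is open, and $P,Q$ are the intersections of $X$ with two complexes. We are also given a complex $L$ of dimension at most $d$, and a thin handlebody $H$, possibly empty, which is disjoint from $L$.

### 4.1 Isolated crossings

**Lemma 4.1.1.** *Suppose $\dim P+\dim Q\le n-1$, and both have codimension at least 2. Let $g\in\tilde G_X$. Suppose that $Q$ is disjoint from $P\cup g(P)$, and that $L$ is disjoint from $g(P)\cup Q$. Then*
$$g=\alpha ab,\qquad a\in\tilde G_{X\setminus Q},\quad b\in\tilde G_{X\setminus P},$$
*where $\alpha$ is supported in $X\cap H'$ for a thin handlebody $H'\supset H$ disjoint from $L$.*

*Proof.* Represent $g$ by a generic isotopy $g_t$. Then $g_t(P)$ meets $Q$ at finitely many times. At each of them, a top dimensional simplex of $g_t(P)$ passes through one of $Q$ at a single point.

If there are no crossings, cut off the vector field generating $g_t$ outside a small neighborhood of the track of $P$. This gives an isotopy $a_t$ supported away from $Q$ which agrees with $g_t$ near $P$. Put $b_t=a_t^{-1}g_t$ and $\alpha=1$.

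Otherwise, consider the last crossing. Just after it, a short arc joins $g_t(P)$ to $Q$, and pushing a finger of $g_t(P)$ back along this arc undoes the crossing. The remaining motion of $P$ is induced by an ambient isotopy supported away from $Q$. This carries the arc to a family of arcs $c_t$, ending with an arc $c_1$ from $g(P)$ to $Q$. Since $1+d<n$, we may perturb $c_1$ to miss $L$.

Now modify the isotopy by holding back the finger along $c_t$, from the time of the crossing onwards. The new isotopy has one crossing fewer. It represents $fg$, where $f$ is the finger isotopy along $c_1$. The support of $f$ may be taken in any neighborhood of $c_1$. By (H1), we can therefore enclose it, together with $H$, in a thin handlebody disjoint from $L$.

The set $fg(P)$ is still disjoint from $L$. Apply induction to $fg$ and the enlarged handlebody. ∎

**Remark 4.1.2.** Having no crossings is an open condition. So in this lemma we may perturb $\alpha$ slightly within $X\cap\operatorname{int}H'$, and then choose $a$ and $b$ again.

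### 4.2 The middle dimension

Let $n=2k\ge4$, and suppose that $P,Q$ are smooth $k$–dimensional submanifolds, closed in $X$, which meet transversely in a finite set.

Under a generic compactly supported isotopy, $g_t(P)$ is transverse to $Q$ except at finitely many times. At each of these, a pair of intersection points is born or dies. A birth is a finger move along a short arc, and a death is the reverse. Between these events, the motion of $g_t(P)$ is induced by an ambient isotopy preserving $Q$.

A finger move takes place in a ball, which we call a *finger ball*. Before the move, it is a regular neighborhood of the guiding arc. After the move, it is a regular neighborhood of a Whitney disk. In both cases it can be shrunk into any neighborhood of the arc or disk, by an isotopy preserving the two submanifolds. Since $d+2<n$, general position gives:

**(F)** A complex of dimension at most $d$ which misses the two submanifolds can be pushed out of a finger ball by an isotopy preserving them. The same holds for an arc which meets them only at its endpoints.

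This holds in dimension 4. It is the step which has no counterpart on a surface.

**Lemma 4.2.1.** *Let $g\in\tilde G_X$, with $g(P)$ transverse to $Q$. Suppose $L$ is disjoint from $g(P)\cup Q$. Then*
$$g=\alpha\,\omega\,ab,\qquad a\in\tilde G_{X\setminus Q},\quad b\in\tilde G_{X\setminus P},$$
*where $\alpha$ and $\omega$ are supported in thin handlebodies $H'\supset H$ and $H''$, both disjoint from $L$.*

*Proof.* We remove the deaths, then the births, and finally the motion of the remaining intersection points.

*Step 1: deaths.* Just after a death there is a short arc from $g_t(P)$ to $Q$, along which a finger move restores the two points. Carry this arc forward in time. Between events, use the ambient isotopy preserving $Q$. Before each later event, use (F) to move the arc out of the ball in which that event takes place. We obtain arcs $c_t$ up to time 1, and we perturb $c_1$ to miss $L$.

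Maintain a thin finger along $c_t$ from the time of the death onwards. This removes the death and creates no new event. The new isotopy represents $fg$, where $f$ is supported in an arbitrarily small neighborhood of $c_1$.

Repeat this for each death, using (H1) as in Lemma 4.1.1. We obtain $\alpha$, supported in a thin handlebody $H'\supset H$ disjoint from $L$, such that $\alpha^{-1}g$ is represented by an isotopy with only births.

*Step 2: births.* Apply the same argument with time reversed, taking the births in the order in which they occur. Each birth becomes a finger move performed at the start. By (F), each new guiding arc can be kept out of the balls of the earlier fingers. Thus
$$\alpha^{-1}g=g'\gamma ,$$
where $\gamma$ is a product of finger moves in disjoint balls, and $g'_t(\gamma(P))$ is transverse to $Q$ for all $t$.

Choose a compactly supported isotopy $\Psi_t$ of $X$, preserving $Q$, with $\Psi_t(\gamma(P))=g'_t(\gamma(P))$. The complex $\Psi_1^{-1}(L)$ misses $\gamma(P)\cup Q$. By (F), we may adjust $\Psi$ so that this complex also misses the finger balls. Then
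$$\omega_1=\Psi\gamma\Psi^{-1}$$
is supported in a disjoint union of balls which misses $L$.

The element $h=\omega_1^{-1}\alpha^{-1}g$ is represented by the isotopy
$$h_t=\Psi_t\circ\big(\gamma_1^{-1}\Psi_t^{-1}g'_t\gamma_1\big),$$
where $\gamma_1$ is the final diffeomorphism of $\gamma$. The factor in parentheses preserves $P$. Hence $h_t(P)=\Psi_t(P)$ is transverse to $Q$ for all $t$.

*Step 3: the intersection points.* The points of $h_t(P)\cap Q$ have the form $y_j(t)=h_t(x_j(t))$, with $x_j(0)=y_j(0)\in P\cap Q$. After a perturbation, the tracks of the $x_j$ form a graph $\Gamma_P\subset P$, and the tracks of the $y_j$ form a graph $\Gamma_Q\subset Q$.

There are isotopies $\sigma_t$ preserving $Q$ and $\tau_t$ preserving $P$, supported in arbitrarily small neighborhoods of $\Gamma_Q$ and $\Gamma_P$, such that
$$h'_t=\sigma_t^{-1}h_t\tau_t$$
is the identity near $P\cap Q$. Indeed, first make the points stationary by sliding along $Q$ and $P$. Near each point, the image of $P$ is then a graph over $P$, which we straighten by germs preserving $Q$. The remaining germs preserve $P$, and can be absorbed into $\tau_t$.

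Now $h'_t(P)$ meets $Q$ only in $P\cap Q$, near which $h'_t$ is stationary. Cutting off the generating vector field as before gives $h'=ab$, with $a\in\tilde G_{X\setminus Q}$ and $b\in\tilde G_{X\setminus P}$. Therefore
$$g=\alpha\cdot\omega_1(h\tau^{-1}h^{-1})\sigma\cdot ab .$$
Let $\omega$ be the middle factor. The graphs $h(\Gamma_P)\subset h(P)$ and $\Gamma_Q$ miss $L$, and were fixed before we chose the supports of $\sigma$ and $\tau$. By (H1), we can arrange that $\omega$ is supported in a thin handlebody disjoint from $L$. ∎

### 4.3 Four factors

Fix $\theta\in\tilde G(M)$, and choose complexes $K,K'$ as follows.

- If $n$ is odd, let $K$ be a skeleton and $K'$ the dual skeleton, perturbed slightly so that it misses $\theta(K)$.
- If $n=2k$, let $K,K'$ be the $k$–skeleta of two triangulations, with $K'$ in general position with respect to $K$ and to $\theta(K)$.

By (H2), both $M\setminus K$ and $M\setminus K'$ are increasing unions of thin handlebodies. Write $K_d,K'_d$ for the $d$–skeleta of $K,K'$.

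**Proposition 4.3.1.** *Let $L$ be a complex of dimension at most $d$, disjoint from $K\cup K'\cup\theta(K)$. Then*
$$\theta=\alpha\,\omega\,ab,\qquad a\in\tilde G_{M\setminus K'},\quad b\in\tilde G_{M\setminus K},$$
*where $\alpha$ and $\omega$ are supported in thin handlebodies $H_1,H_2$ disjoint from $L$. If $n$ is odd, we may take $\omega=1$.*

*Proof.* For $n$ odd, this is Lemma 4.1.1 with $P=K$ and $Q=K'$.

Let $n$ be even. First apply Lemma 4.1.1 to $P=K_d$ and $Q=K'$. This gives
$$\theta=\alpha_1a_1\theta_1,\qquad a_1\in\tilde G_{M\setminus K'},\quad\theta_1\in\tilde G_{M\setminus K_d},$$
with $\alpha_1$ supported in a thin handlebody $H$ disjoint from $L$. By Remark 4.1.2, we may assume that $\theta_1(K)$ is in general position with respect to $K'$. The complex $a_1^{-1}(L)$ misses $\theta_1(K)\cup K'$. We use it in place of $L$ in the next two steps, and we start them with the handlebody $a_1^{-1}(H)$.

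Apply Lemma 4.1.1 in $M\setminus K_d$, with $P=K\setminus K_d$ and $Q=K'_d$. This gives
$$\theta_1=\alpha_2\,g\,b_2,\qquad g\in\tilde G_X,\quad b_2\in\tilde G_{M\setminus K},$$
where $X=M\setminus(K_d\cup K'_d)$. Again we may assume that $g(K)$ is in general position with respect to $K'$.

In $X$, the complexes $K$ and $K'$ are smooth $k$–dimensional submanifolds. Lemma 4.2.1 gives $g=\alpha_3\omega_3a_3b_3$. At each step we have enlarged the previous handlebody, so $a_1^{-1}\alpha_1a_1$, $\alpha_2$ and $\alpha_3$ are supported in a common thin handlebody which misses $a_1^{-1}(L)$. Finally,
$$\theta=\big(\alpha_1\,a_1\alpha_2\alpha_3a_1^{-1}\big)\big(a_1\omega_3a_1^{-1}\big)\big(a_1a_3\big)\big(b_3b_2\big).\qquad∎$$

## 5 Commutator length and flat bundles

### 5.1 Two commutators

The first commutator will trade the two large factors $a,b$ for an error with thin support. For any $a,b,C$, direct multiplication gives

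$$[\,aC^{-1},\,b^{-1}C\,]=a\,t\,b,\qquad t=(C^{-1}b^{-1}C)(Ca^{-1}C^{-1}). \tag{3}$$

The second commutator will absorb this error by Proposition 3.2.1. The auxiliary element $\omega_0$ of that proposition is cancelled by feeding its inverse into the first commutator.

**Theorem A.** *Let $M$ be a closed connected smooth manifold of dimension at least 3. Every element of $\tilde G(M)$ is a product of two commutators.*

*Proof.* Given $\theta$, choose $K,K'$ as in Section 4.3. By general position, there are disjoint skeleta $L_1,L_2$ which miss $K\cup K'\cup\theta(K)$. Apply Proposition 4.3.1 with $L=L_1\cup L_2$, and write $\theta=\alpha\omega ab$. The set $a(K)=\omega^{-1}\alpha^{-1}\theta(K)$ misses $L$, and so does $a(K')=K'$.

*The pockets.* If $n$ is even, put $Y_1=H_1$. By (H1), choose a thin handlebody $Y_2$, disjoint from $L$, whose interior contains $H_2\cup a(K_d)\cup a(K'_d)$.

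If $n$ is odd, put $Y_2=\emptyset$. Choose a thin handlebody $Y_1$, disjoint from $L$, whose interior contains $H_1\cup a(K_d)\cup a(K'_d)$.

Take disjoint regular neighborhoods $R_1,R_2$ of $L_1,L_2$ which miss $Y_1\cup Y_2\cup K'$. Let $\Pi_i\subset R_i$ be a bicollar of the boundary of a smaller regular neighborhood of $L_i$, with its positive half on the inside. Parts (2) and (3) of Lemma 2.2.2 make these into independent pockets for $Y_1,Y_2$. When $n$ is odd we use only $\Pi_1$, and part (3) is not needed.

Let $\omega_0$ be given by Proposition 3.2.1, and put $a'=\omega_0^{-1}a$. This element is still supported in $M\setminus K'$.

*The first commutator.* Choose thin handlebodies $Y_a\subset M\setminus K'$ and $Y_b\subset M\setminus K$ which support $a'$ and $b$. Then choose disjoint regular neighborhoods $N,N'$ of $K_d,K'_d$, so small that:

- $N$ misses $Y_b$, and $N'$ misses $Y_a$;
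- $a(N\cup N')$ lies in the interior of $Y_2$ if $n$ is even, and of $Y_1$ if $n$ is odd.

We claim there is $C\in\tilde G(M)$ with $C(Y_a)\subset N$ and $C^{-1}(Y_b)\subset N'$. If $n$ is odd, the region between the dual skeleta is a product, and we push a long way along it towards $K$. If $n$ is even, Lemma 2.2.2 gives an element $C_a$ which takes $Y_a$ into $N$ and is the identity on $N'$. It also gives $C_b$ which takes $Y_b$ into $N'$ and is the identity on $N$. Put $C=C_b^{-1}C_a$.

Apply (3) to $a',b,C$. The resulting element $t$ is supported in $N\cup N'$, and
$$a'b=\varphi\,[\,a'C^{-1},\,b^{-1}C\,],\qquad \varphi=a't^{-1}a'^{-1}.$$
Since $\omega_0$ acts trivially on $Y_1\cup Y_2$, we have $a'(N\cup N')=a(N\cup N')$. So $\varphi$ is supported in $Y_2$ if $n$ is even, and in $Y_1$ if $n$ is odd. In particular it commutes with $\omega_0$.

*The second commutator.* We now have
$$\theta=\alpha\,\omega\,\omega_0\,a'b=(\alpha\,\omega\,\varphi\,\omega_0)\,[\,a'C^{-1},\,b^{-1}C\,].$$
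If $n$ is even, put $y_1=\alpha$ and $y_2=\omega\varphi$. If $n$ is odd, put $y_1=\alpha\varphi$ and $y_2=1$. In both cases the first factor is $y_1y_2\omega_0$, which is a commutator by Proposition 3.2.1. ∎

**Theorem B.** *If $M$ is closed and connected of dimension at least 3, then $G(M)$ is bounded.*

*Proof.* Fix a regular neighborhood $R$ of a skeleton. Its interior is *portable* in the sense of [BIP]: it is compressed by a flow into a compact core, and this core can be displaced from itself because $2d<n$. By [BIP, Theorem 1.17], the identity component of the group of compactly supported diffeomorphisms of a portable manifold is bounded. So a conjugation-invariant norm on $G(M)$ is bounded by some constant $B$ on the image of $\tilde G_{\operatorname{int}R}$.

By Proposition 4.3.1 and Lemma 2.2.2(1), every element of $G(M)$ is a product of four conjugates of elements of this subgroup. Its norm is therefore at most $4B$. ∎

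### 5.2 Flat bundles

**Theorem C.** *Let $M$ be closed and connected of dimension at least 3. Every $M$–bundle with structure group $G(M)$ over a closed oriented surface of genus at least 2 has a $C^\infty$ flat structure.*

*Proof.* The bundle is classified by an element $z$ of $\pi_1(G(M))=\ker(\tilde G(M)\to G(M))$. By Theorem A, write $z=[x_1,y_1][x_2,y_2]$. Send the first four standard generators of the surface group to the images of $x_1,y_1,x_2,y_2$ in $G(M)$, and send the others to the identity. This defines a representation. With the usual sign convention, the associated flat bundle is classified by the product of the commutators of lifts of the generators [Mi], which is $z$. ∎

The following well-known argument shows that Theorems A and C are sharp in every dimension.

**Example 5.2.1.** Let $M=\mathbb R^n/\mathbb Z^n$. The group $\tilde G(M)$ acts on $\mathbb R^n$, commuting with $\mathbb Z^n$. Let $z$ be the loop of translations by $sv$, $0\le s\le 1$, for a nonzero $v\in\mathbb Z^n$.

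Suppose $z=[x,y]$. Then $x$ and $y$ act on $M$ by commuting diffeomorphisms, so they preserve a probability measure $\mu$. The mean displacement
$$g\mapsto\int_M\big(g(p)-p\big)\,d\mu(p)$$
is a homomorphism from $\langle x,y\rangle$ to $\mathbb R^n$. It vanishes on commutators, but takes the value $v$ on $z$. So $z$ is not a commutator.

Our methods leave two natural problems open.

**Question 5.2.2.** If $\dim M\ge3$, is every element of $G(M)$ itself a single commutator?

**Question 5.2.3.** Does Theorem C hold for all smooth $M$–bundles, including those with nontrivial monodromy in $\pi_0\mathrm{Diff}(M)$?

## 6 Extending actions over the disk

In this last section we return to the plane. As in [Ca], one handle acts by a radial contraction. It carries the error in the surface relation into a small disk, where the second handle absorbs it.

**Theorem D.** *Let $\Sigma$ be a closed oriented surface of genus at least 2. Every homomorphism $\rho\colon\pi_1(\Sigma)\to\mathrm{Diff}^+(S^1)$ extends to a $C^\infty$ action on the closed disk.*

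*Proof.* Write the surface relation as $[t,c]\prod_{i=2}^h[u_i,v_i]=1$, and let $r$ be the radial coordinate on the unit disk. The group $\mathrm{Diff}^+(S^1)$ is connected. So for each generator $s$, there is a diffeomorphism $\bar s$ of the disk which preserves $r$, acts by $\rho(s)$ on each circle with $r\ge1/2$, and is the identity for $r\le1/4$. Put $W=\prod_{i\ge2}[\bar u_i,\bar v_i]$.

Let $\Delta=\{r<1/4\}$, and let $Y\subset\Delta$ be a small closed disk about the origin. A bicollar of the boundary of a second, disjoint disk is a pocket for $Y$ in $\Delta$. By Smale's theorem [Sm], every compactly supported diffeomorphism of $\operatorname{int}Y$ is isotopic to the identity with compact support. So Proposition 3.2.1 gives a compactly supported diffeomorphism $\omega_0$ of $\Delta$ with the following property: for every diffeomorphism $y$ compactly supported in $\operatorname{int}Y$, the product $y\omega_0$ is a commutator of compactly supported diffeomorphisms of $\Delta$.

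Choose a radial diffeomorphism $\Phi$ which does not increase $r$, is the identity near the boundary, and takes $\{r\le1/2\}$ into $\operatorname{int}Y$. Put
$$C=\Phi\bar c,\qquad \varepsilon=[\bar t,C]\,\omega_0W .$$
Since $\Phi^{-1}$ does not decrease $r$, the commutator $[\bar t,C]$ acts by $[\rho(t),\rho(c)]$ on each circle with $r\ge1/2$. Hence $\varepsilon$ is the identity there, and $y=C\varepsilon^{-1}C^{-1}$ is compactly supported in $\operatorname{int}Y$.

We have $[\varepsilon^{-1}\bar t,C]=\varepsilon^{-1}[\bar t,C]\,y^{-1}$, and therefore
$$[\varepsilon^{-1}\bar t,C]\;y\omega_0\;W=1 .$$
Write $y\omega_0=[p,q]$ with $p,q$ supported in $\Delta$. These commute with every $\bar u_i$ and $\bar v_i$, so
$$[\varepsilon^{-1}\bar t,\,C]\;[\,p\bar u_2,\,q\bar v_2\,]\;\prod_{i\ge3}[\bar u_i,\bar v_i]=1 .$$
This defines a smooth action of $\pi_1(\Sigma)$ on the disk. On every circle close to the boundary, it is equal to $\rho$. ∎

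## References

[Ba] A. Banyaga, *The structure of classical diffeomorphism groups*, Kluwer (1997).

[Bo] J. Bowden, *Flat structures on surface bundles*, Algebr. Geom. Topol. 11 (2011) 2207–2235.

[BHW] J. Bowden, S. Hensel, R. Webb, *Quasi-morphisms on surface diffeom orphism groups*, J. Amer. Math. Soc. 35 (2022) 211–231.

[BIP] D. Burago, S. Ivanov, L. Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008) 221–250.

[Ca] D. Calegari, *Circular groups, planar groups, and the Euler class*, Geom. Topol. Monogr. 7 (2004) 431–491.

[FQ] M. Freedman, F. Quinn, *Topology of 4–manifolds*, Princeton University Press (1990).

[Gh] É. Ghys, *Prolongements des difféomorphismes de la sphère*, Enseign. Math. 37 (1991) 45–59.

[HRT] S. Haller, T. Rybicki, J. Teichmann, *Smooth perfectness for the group of diffeomorphisms*, J. Geom. Mech. 5 (2013) 281–294.

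[Ma] K. Mann, *Unboundedness of some higher Euler classes*, Algebr. Geom. Topol. 20 (2020) 1221–1234.

[MT] K. Mann, B. Tshishiku, *Realization problems for diffeomorphism groups*, arXiv:1802.00490.

[Mi] J. Milnor, *On the existence of a connection with curvature zero*, Comment. Math. Helv. 32 (1958) 215–223.

[Qu] F. Quinn, *Isotopy of 4–manifolds*, J. Differential Geom. 24 (1986) 343–372.

[Sm] S. Smale, *Diffeomorphisms of the 2–sphere*, Proc. Amer. Math. Soc. 10 (1959) 621–626.

[Th] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974) 304–307.

[Ts1] T. Tsuboi, *On the uniform perfectness of diffeomorphism groups*, Adv. Stud. Pure Math. 52 (2008) 505–524.

[Ts2] T. Tsuboi, *On the uniform perfectness of the groups of diffeomorphisms of even-dimensional manifolds*, Comment. Math. Helv. 87 (2012) 141–185.

[Wo] J. Wood, *Bundles with totally disconnected structure group*, Comment. Math. Helv. 46 (1971) 257–273.
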